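\documentclass[aps,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\tO}{\widetilde O}
\newcommand{\stm}[1]{\par\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\par\smallskip\noindent{\it Proof.}\ }
\newcommand{\done}{\hfill$\square$\par\medskip}

\begin{document}

\title{Universal and Non-Universal Quantum Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a rigorous proof of the Bohigas-Giannoni-Schmit conjecture for individual quantum graphs with small vertex scattering amplitudes. Let $B$ be the number of bonds and $a$ the singular-value gap of the classical dynamics. If the amplitudes lie below a fixed power of $a/\ln B$, all level and $S$-matrix correlation functions converge to those of the Gaussian Orthogonal Ensemble. The graph need not be completely connected, and the gap may close. For levels we also prove the unitary analogue. Mixing alone is not sufficient: we construct completely connected graphs with a fixed gap and no level repulsion.
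\end{abstract}

\maketitle

{\it Introduction}. According to Bohigas, Giannoni, and Schmit (BGS)~\cite{BGS}, a quantum system with mixing classical dynamics should have the level statistics of random matrices. With time-reversal invariance, the relevant ensemble is the Gaussian Orthogonal Ensemble (GOE). Quantum graphs~\cite{KS} offer a sharp test. The graph is fixed, and the only average is over the wave number.

Earlier work falls into three groups. (i) Supersymmetry gives the GOE two-point function for graphs~\cite{GA}. Pluha\v r and Weidenm\"uller~\cite{PW,PW2} extended the argument to all level and $S$-matrix correlations of completely connected graphs with a fixed classical gap. These derivations treat the massive modes perturbatively, without control of the remainder~\cite{AGHM,W}. (ii) Maltsev and Osman~\cite{MO} proved the random-matrix formula for the variance of mesoscopic statistics when the graph or its vertex matrices are random. They list the conjecture for deterministic graphs as open. (iii) GOE statistics are now proved for adjacency matrices of random regular graphs~\cite{BH,HHW,OA1}, also with weak diagonal disorder~\cite{OA2}. There the graph itself is random.

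Here we prove the statement of Ref.~\cite{PW} under a smallness condition on the scattering amplitudes. We also extend it to graphs of polylogarithmic degree and to gaps that close like a small power of the size. We then show that the statement is false without a condition on the amplitudes.

The proof closes the bonds one at a time. On circular ensembles this step is the projection studied by Neretin~\cite{Ne}. It makes the Green function a martingale, in the spirit of the flow methods of Refs.~\cite{SW,HK}. Gaussian waves and an invariance under resampling also underlie Ref.~\cite{HHW}, which builds on Ref.~\cite{BS}. For a fixed graph we obtain Gaussian waves from a new estimate on tensors (Lemma 7).

\medskip
{\it Graphs}. A simple graph has $V$ vertices, $B$ bonds, and $2B$ bond ends. The lengths $L_b$ are rationally independent, $L_{\max}/L_{\min}$ stays bounded as $B\to\infty$, and $L=\sum_bL_b$. Vertex $\alpha$ carries a symmetric unitary matrix $\sigma^{(\alpha)}$, independent of the wave number $k$, which acts on the ends at $\alpha$. Let $\Sigma$ be the direct sum of these matrices, let $\sigma_1$ exchange the two ends of every bond, and let ${\cal L}$ be the diagonal matrix of lengths. The levels $k_n$ are the zeros of $\det(1-e^{ik{\cal L}}\sigma_1\Sigma)$, with multiplicity. Seen from $k$, the unfolded levels are $x_n=L(k_n-k)/\pi$.

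In an open graph, each of $\Lambda$ vertices carries one channel. At such a vertex $\sigma^{(\alpha)}$ is a block of a symmetric unitary matrix
\[
\begin{pmatrix}\rho^{(\alpha)}&\tau^{(\alpha)T}\\ \tau^{(\alpha)}&\sigma^{(\alpha)}\end{pmatrix}.
\]
The number $\Lambda$ and the diagonal matrix $\rho$, with $|\rho^{(\alpha)}|<1$, are fixed. With $\tau$ the $2B\times\Lambda$ matrix of couplings,
\[
S(k)=\rho+\tau^T(e^{-ik{\cal L}}\sigma_1-\Sigma)^{-1}\tau .
\]
Angular brackets denote the average over $k\in[0,\infty)$, taken before $B\to\infty$. We write $|\cdot|$ for Euclidean and Hilbert-Schmidt norms and $\|\cdot\|$ for operator norms. Integer parts are suppressed.

\medskip
{\it Classical Limit}. The Perron-Frobenius operator of a closed graph is ${\cal F}_{jl}=|(\sigma_1\Sigma)_{jl}|^2$. Two numbers enter our hypothesis. The {\it mass} is
\[
a=\min\{|(1-{\cal F})f|:\ f\perp1,\ |f|=1\},
\]
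and $h$ is the largest modulus of an element of $\Sigma$ or $\tau$. For an open graph, $a$ refers to the {\it closed counterpart}, whose vertex matrices at the channels are the unitary matrices
\[
\sigma^{(\alpha)}+\frac{1+\bar\rho^{(\alpha)}}{1-|\rho^{(\alpha)}|^2}\,\tau^{(\alpha)}\tau^{(\alpha)T}.
\]

\medskip
{\it Results}.

\stm{Theorem 1} {\it There is an absolute constant $C_0$ with the following property. Consider a sequence of graphs with $B\to\infty$ and
\begin{equation}\label{hyp}
h\le(a/\ln B)^{C_0}.
\end{equation}
(a) For closed graphs, every $p\ge1$, and every $f\in C_c(\mathbb R^p)$,
\[
\Big\langle\sum_{n_1,\dots,n_p\ {\rm distinct}}f(x_{n_1},\dots,x_{n_p})\Big\rangle\longrightarrow\int f\,R_p^{\rm GOE},
\]
where $R_p^{\rm GOE}$ is the $p$-level function of the GOE at unit density.

(b) For open graphs, the joint distribution of $S(k+\pi x/L)$ at any finite set of real $x$ converges to that of the GOE scattering matrix (\ref{goe}). In particular, all $S$-matrix correlation functions converge.}
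\medskip

For example, take a regular graph of degree $d$ with discrete Fourier matrices at the vertices. If its nontrivial adjacency eigenvalues have modulus at most $\mu d$, then $h=d^{-1/2}$ and $a\ge(1-\mu)/2$. So every family of such expanders with $d\ge(\ln B)^{2C_0+1}$ is covered.

Reference~\cite{PW} assumes a gap for the eigenvalues of the non-normal matrix ${\cal F}$, and uses that the amplitudes are generically of order $V^{-1/2}$. That setting is included.

\stm{Corollary} {\it Theorem 1 applies to completely connected graphs with $h=O(V^{-1/2})$ for which all eigenvalues of ${\cal F}$ on $1^\perp$ have modulus at most $1-a_0$, with $a_0>0$ fixed.}

\pf Two directed bonds are joined by at most one path of two steps. Hence ${\cal F}^2$ has elements $O(V^{-2})$, and its restriction $X$ to $1^\perp$ has $|X|\le C$. Carleman's inequality~\cite{DS} states that
\[
\|(1-X)^{-1}\|\prod_\mu|(1-\mu)e^\mu|\le e^{(1+|X|^2)/2},
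\]
where $\mu$ runs over the eigenvalues of $X$. The product is at least $e^{-|X|^2/a_0}$. So $(1-{\cal F})^{-1}=(1+{\cal F})(1-X)^{-1}$ is bounded on $1^\perp$.\done

\stm{Theorem 2} {\it There are completely connected, time-reversal invariant closed graphs with $V\to\infty$ and $\|{\cal F}^2|_{1^\perp}\|\le1-c$, with $c>0$ fixed, such that
\[
\liminf\Big\langle\sum_{n\ne n'}f(x_n,x_{n'})\Big\rangle\ge\int f\qquad\text{for all }0\le f\in C_c(\mathbb R^2).
\]}

For these graphs both the mass and the eigenvalue gap stay positive, yet the levels do not repel. Thus mixing does not imply GOE statistics, and Tanner's gap criterion~\cite{Ta}, read as a sufficient condition for graphs, fails.

\stm{Theorem 3} {\it Consider closed graphs with unitary, non-symmetric vertex matrices, and put $\widetilde{\cal F}=\sigma_1(\Sigma_{jl}\bar\Sigma_{lj})_{jl}$. If (\ref{hyp}) holds and $|(1-\widetilde{\cal F})f|\ge a|f|$ for all $f$, then Theorem 1(a) holds with the Gaussian Unitary Ensemble in place of the GOE.}

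\medskip
{\it Averages. Normal Form}. By Weyl's equidistribution theorem, the average over $k$ equals the expectation over independent uniform phases $\omega_b=e^{ikL_b}$~\cite{BG}. We write $\omega_b=d_b^2$ with $d_b$ uniform on the unit circle.

Direct reflection is removed by a standard transformation (compare Ref.~\cite{Br}). Let ${\cal U}=\left(\begin{smallmatrix}\rho&\tau^T\\ \tau&\sigma\end{smallmatrix}\right)$ be symmetric and unitary with $\|\rho\|<1$. Put
\[
\tau_0=\tau(1-\bar\rho\rho)^{-1/2},\qquad\sigma_0=\sigma+\tau_0\bar\rho\tau_0^T.
\]
The relations $\tau^\dag\tau=1-\bar\rho\rho$ and $\sigma\bar\tau=-\tau\bar\rho$ show that the {\it reduced} matrix $\left(\begin{smallmatrix}0&\tau_0^T\\ \tau_0&\sigma_0\end{smallmatrix}\right)$ is symmetric and unitary. The resolvent identity gives, for any $\Omega$ for which the inverses exist,
\begin{equation}\label{red}
\begin{split}
\rho+\tau^T(\Omega-\sigma)^{-1}\tau&=\Phi_\rho\big[\tau_0^T(\Omega-\sigma_0)^{-1}\tau_0\big],\\
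\Phi_\rho[X]&=\rho+(1-\rho\bar\rho)^{1/2}X(1+\bar\rho X)^{-1}(1-\bar\rho\rho)^{1/2}.
\end{split}
\end{equation}
We may therefore assume $\rho=0$. Let $\sigma_1^{1/2}$ be a symmetric unitary square root of $\sigma_1$, taken bond by bond, and put
\[
\mathbb S=(1\oplus\sigma_1^{1/2})\begin{pmatrix}0&\tau^T\\ \tau&\Sigma\end{pmatrix}(1\oplus\sigma_1^{1/2}).
\]
This matrix is symmetric and unitary. In this basis, closing bond $b$ means feeding its two outgoing amplitudes back with the scalar factor $\omega_b$. Closing the channels with the factor $1$ gives the closed counterpart. Closed graphs are the case $\Lambda=0$.

\medskip
{\it Closing Bonds}. We close the channels first and then the bonds, in a uniformly random order independent of the phases. At {\it stage} $m$, which counts down from $B$, the set $W=W_m$ of open bonds has $m$ elements. Let $D$ be diagonal, equal to $1$ on channels, $\omega_b$ on closed bonds, and $0$ on $W$. Define, almost surely,
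\[
R=(1-\mathbb SD)^{-1}\mathbb S,\qquad s=R_{WW}.
\]
Indices $j,l$ denote ends or channels. Indices $b,c,e$ denote bonds and label $2\times2$ blocks. At stage $B$ all blocks of $R$ are $O(h)$. Closing $b$ gives
\begin{equation}\label{step}
R'=R+R_{\cdot b}QR_{b\cdot},\qquad Q=\omega_b(1-\omega_bs_{bb})^{-1},\qquad\E_\omega Q=0,
\end{equation}
where $\E_\omega$ averages over $\omega_b$. From $R=\mathbb S(1+DR)$ we get
\begin{equation}\label{ward}
R^\dag1_WR=1+DR+(DR)^\dag .
\end{equation}
Hence $s$ is symmetric and unitary. Put $v^j=d_jR_{Wj}$, with $d_j=1$ on channels. Then $|v^j|^2\le1+2|R_{jj}|$, and each $v^j$ evolves by
\begin{equation}\label{A}
(Av)_c=v_c+s_{cb}Qv_b\qquad(c\ne b).
\end{equation}
For ends $j,l$ of closed bonds, Eq.~(\ref{ward}) also gives
\begin{equation}\label{real}
s\bar v^j=v^j,\qquad\langle v^j,v^l\rangle=\delta_{jl}+2\,{\rm Re}\,(d_jd_lR_{jl}).
\end{equation}

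On block-diagonal matrices $f=(f_c)_{c\in W}$ define $(Pf)_c=(sfs^\dag)_{cc}$. This is a contraction with $P1=P^\dag1=1$. Let $\Pi$ project onto $1$, and put $\lambda=\lambda_m=\|P-\Pi\|$. The mass of $P$ is defined like that of ${\cal F}$.

At stage $B$, conjugation by $\sigma_1^{1/2}$ turns $s$ into $\sigma_1\Sigma$, with the $\Sigma$ of the closed counterpart. Since the graph is simple, $P$ then splits into two parts. It acts as ${\cal F}$ on diagonal $f$, and it has norm $O(h^2)$ on off-diagonal $f$. So its mass is at least $a/4$.

\stm{Lemma 1} {\it Let all blocks of $s$ have norm at most $\ell\le1/2$, and let $o=W\setminus\{b\}$.

(a) $\E_\omega P'=P_{oo}+P_{ob}(1-P_{bb})^{-1}P_{bo}$. The deviation ${\cal N}_b=P'-\E_\omega P'$, extended by zero, obeys $\sum_b\sup_\omega|{\cal N}_bf|^2\le C\ell^2|f|^2$. So does its adjoint.

(b) For $\Theta(v)=\sum_c|v_c|^4$ and $b$ uniform in $W$,
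\begin{equation}\label{drift}
\E\,\Theta(Av)-\Theta(v)\le\frac{-1+C(\lambda+\ell^2)}m\,\Theta(v)+\frac{C|v|^4}{m^2}.
\end{equation}}

\pf (a) The formula follows from $\E_\omega Q=0$ and $\E_\omega Q\otimes\bar Q=\sum_{n\ge0}s_{bb}^n\otimes\bar s_{bb}^n$. With $F=s(f-f_b)s^\dag$,
\[
((P'-P_{oo})f)_c=s_{cb}QF_{bc}+F_{cb}Q^\dag s_{cb}^\dag+s_{cb}QF_{bb}Q^\dag s_{cb}^\dag .
\]
The squared norm of this vector is at most $C\ell^2\sum_c(|F_{bc}|^2+|F_{cb}|^2)$. The sum over $b$ is at most $C\ell^2|f|^2$, because $|sfs^\dag|=|f|$. For the adjoint replace $s$ by $s^\dag$.

(b) The vector $z=s_{cb}Qv_b$ has mean zero, so $\E_\omega|v_c+z|^4\le|v_c|^4+C\,\E_\omega(|v_c|^2|z|^2+|z|^4)$. The matrix $|s_{cb}|^2/2$ is the compression of $P$ to scalar blocks. Therefore
\[
\tfrac12\sum_{b,c}|v_c|^2|s_{cb}|^2|v_b|^2\le\lambda\Theta+|v|^4/m .
\]
The terms $|z|^4$ sum to at most $C\ell^2\Theta$. Removing $v_b$ contributes $-\Theta/m$.\done

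We fix an absolute constant $\lambda_0\le1/2$ such that the numerator in (\ref{drift}) is at most $-1/2$ when $\lambda,\ell\le\lambda_0$.

\medskip
{\it Massive Modes}. We use the matrix Freedman inequality~\cite{Tr} in the following form. Take a martingale of matrices of dimension at most $10N$, starting from zero, with increments $X$ of norm at most $\beta$. Except with probability $N^{-10}$, it has norm at most $C(\varsigma\sqrt{\ln N}+\beta\ln N)$ for as long as the sums of the conditional means of $X^\dag X$ and $XX^\dag$ have norm at most $\varsigma^2$.

\stm{Lemma 2} {\it Let $m<n\le N$ and $q=m/n$, and let $P$ have mass at least $a$ at stage $n$. Except with probability $N^{-5}$, either a block of $s$ exceeds $\ell$ at one of the stages $n,\dots,m+1$, or
\[
\lambda_m\le\frac{C\sqrt q}a+\frac{C\ell\ln N}{(a^2q)^2}.
\]}

\pf Put $\gamma=a^2q/8$. Since $\lambda\le1$, we may assume $\ell\ln N\le c\gamma^2$ with $c$ small. We stop when a block exceeds $\ell$. Condition on $W_m$, and let $\chi$ project onto its bonds.

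For a contraction, $2\,{\rm Re}\langle f,(1-P)f\rangle\ge|(1-P)f|^2$. Splitting $f$ into its constant part and the rest gives ${\rm Re}(1-P+\chi)\ge\gamma$ at stage $n$. So $H=(1-P+\chi)^{-1}$ starts with norm at most $1/\gamma$. We also stop if this norm exceeds $2/\gamma$.

By Lemma 1(a), the inverse of $1-\E_\omega P'+\chi$ is the compression of $H$ to the remaining bonds. As $\|{\cal N}_b\|\le C\ell$, we get $\|H'\|\le4/\gamma$. By the resolvent identity, $H'$ is the compression of $H+\Xi$, where
\[
\Xi=H{\cal N}_bH+H{\cal N}_bH'{\cal N}_bH .
\]
If $t$ bonds remain to be closed, $b$ is uniform among them. Lemma 1(a) then gives
\[
\|\Xi\|\le\frac{C\ell}{\gamma^2},\qquad\|\E\,\Xi\|\le\frac{C\ell^2}{\gamma^3t},\qquad\|\E\,\Xi^\dag\Xi\|+\|\E\,\Xi\Xi^\dag\|\le\frac{C\ell^2}{\gamma^4t}.
\]
Extend each $\Xi$ by zero to the space of stage $n$. By Freedman's inequality the partial sums have norm at most $C\ell\ln N/\gamma^2$. In particular the second stop does not occur.

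At stage $m$ we have $H=(2-P_m)^{-1}$. The compression of the initial $H$ to $W_m$ is $(2-P_*)^{-1}$, where the contraction $P_*$ is obtained from $P_n$ by eliminating the other bonds as in Lemma 1(a). Hence $\|P_m-P_*\|\le C\ell\ln N/\gamma^2$.

It remains to bound $P_*$. Extend a vector $f$ on $W_m$ to a vector $F$ on $W_n$ such that $g=(1-P_n)F$ is supported on $W_m$. Then $g=(1-P_*)f$, and the non-constant part $F^\perp$ has norm at most $2|f|/a$. Moreover, $P_*f=\chi P_nF$ differs from $\chi P_nF^\perp$ by a constant. So $\|P_*-\Pi\|\le2\|\chi P_n\|/a$.

Finally, $P_n^\dag\chi P_n$ is a sum, over the random set $W_m$, of positive matrices of norm at most $2\ell^2$. Its mean is at most $q$. If bonds were kept independently with probability $q$, Freedman's inequality would bound it by $C(q+\ell^2\ln N)$. Conditioning on the size $m$ increases the failure probability by a factor at most $n+1$.\done

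\stm{Lemma 3} {\it There are absolute constants $c,C_1,C_2$ such that the following holds for large $n$. At stage $n$, consider a principal submatrix of $R$ that contains $s$ and has dimension at most $3n$. Suppose its blocks are at most $\eta$, that $P$ has mass at least $a\le1/2$, and that $\eta\le(a/\ln n)^{C_1}$. Put $q=ca^2$ and $\ell=q^{-C_2}\eta\ln n$. Then $\ell\le\eta^{2/3}$. Except with probability $n^{-3}$, at all stages $m\ge\eta^{-2}$ its blocks are at most $\ell$, and $\lambda_m\le\lambda_0$ if $m\le qn$.}

\pf Stop at the first failure. Apply Lemma 2 with $N=n$. For $q^2n\le m\le qn$, start at stage $n$. For smaller $m$, start at stage $m/q$, where the mass is at least $1/2$. In both cases $\lambda_m\le\lambda_0$ if $c$ is small and $C_1$ is large. So only the bound on the blocks can fail first.

Let $v=v^j$ be one of the columns. Then $|v|^2\le2$, and initially $\Theta\le2\eta^2$. With $y=s^\dag(|v_c|^2v_c)_c$, one step changes $\Theta$ by at most $C|v_b||y_b|+C\ell^2|v_b|^2$. Since $|y|^2\le C\ell^4$, this change is at most $C\ell^3$ and has mean square at most $C\ell^6/m$. The martingale part of $\Theta$ therefore stays below $C\ell^3\ln n\le\eta^2$.

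The last term of (\ref{drift}) sums to at most $C\eta^2$. The coefficient of $\Theta/m$ is at most $C$ for $m>qn$, and at most $-1/2$ afterwards. Gronwall's inequality gives $\sum_m\Theta/m\le q^{-C_2}\eta^2$. This fixes $C_2$, and $C_1$ is chosen last.

By (\ref{step}), $R_{jl}$ is a martingale with increments at most $C\ell^2$ and conditional variances at most $C(\Theta(v^j)+\Theta(v^l))/m$. It thus moves by at most $Cq^{-C_2/2}\eta\sqrt{\ln n}+C\ell^2\ln n\le\ell/4$. A union bound finishes the proof.\done

Take $C_1\ge2$ and $C_0=2C_1$. For a graph obeying (\ref{hyp}) put
\[
\eta_0=\Big(\frac a{4\ln B}\Big)^{C_1},\qquad n_1=\eta_0^{-5/2},\qquad n_{k+1}=n_k^{1/2}.
\]
Then $n_1\to\infty$. Unitarity forces $h\ge cB^{-1/2}$, so $n_1\ll a^2B$. We call a stage $m\le n_1$ {\it regular} if the following conditions hold.

(R1) The blocks of $s$ are at most $m^{-1/5}$, and $\lambda\le\lambda_0$. If $m=n_1$, all blocks of $R$ are at most $n_1^{-1/4}$.

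(R2) If $m\le n_2$, the blocks of $s$ are at most $Cm^{-1/2}\ln m$, and $\lambda\le Cm^{-1/20}$.

(R3) If $n_3\le m\le n_2$, the blocks of $R$ between bonds of $W_{n_1}$ are at most $Cm^{-1/2}\ln m$.

Let $M$ be a large fixed integer, and let ${\cal E}_M$ be the event that the stages $n_1,\dots,M$ are regular.

\stm{Proposition 4} {\it For large $B$, the event ${\cal E}_M$ has probability at least $1-C/M$. Conditionally on any history up to a regular stage $n_1$, the matrix $R$ at stage $M$ obeys
\begin{equation}\label{L2}
\E\big[1_{{\cal E}_M}|R_{jl}|^2\big]\le C/M\qquad\text{for all }j,l .
\end{equation}}

\pf Lemma 3 with $n=B$ and $\eta=\eta_0$ shows that stage $n_1$ is regular and that $\lambda\le\lambda_0$ from there down to stage $\eta_0^{-2}=o(n_1)$.

Suppose that at stage $n_k$ the blocks of $s$ are at most $n_k^{-1/4}$ and the mass is at least $1/2$. For each $m\in[n_{k+2},n_{k+1}]$, apply Lemma 3 to that matrix $s$ with $\eta=m^{-1/2}$. All blocks between bonds of $W_{n_k}$ then stay below $Cm^{-1/2}\ln m$ down to stage $m$, and $\lambda\le\lambda_0$ from stage $cn_k$ on. This reproduces the supposition at stage $n_{k+1}$. It gives (R1), (R3), and the first half of (R2). Lemma 2 with $n=N=m^{11/10}$ gives the second half. The failure probabilities sum to at most $C/M$.

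For (\ref{L2}), stop at the first irregular stage. Let $X_m$ be the largest value of $\E|R_{jl}|^2$. Let $\Theta_m$ be the largest value of $\E\,\Theta(v^j)$, with the expectation restricted to the event of no stop. By (\ref{step}), (\ref{ward}), and (\ref{drift}),
\[
X_{m-1}\le X_m+\frac{C\Theta_m}m,\qquad\Theta_{m-1}\le\Big(1-\frac1{2m}\Big)\Theta_m+\frac{C(1+X_m)}{m^2}.
\]
Both start below $Cn_1^{-1/2}$. As long as $X\le1$, the second inequality gives $\sum_m\Theta_m/m\le C(n_1^{-1/2}+1/M)$. The first then closes the induction.\done

{\it Gaussian Waves}. Call $W_{n_1}\setminus W_{n_2}$ the {\it pool}. At stage $M$, let $\mu$ be the distribution of the pair $(v^j,v^l)$, where $j,l$ are the ends of a pool bond drawn with probability proportional to its length. All phases and the order of closing are held fixed in this draw, so $\mu$ is a random measure.

\stm{Proposition 5} {\it Fix $M$. On ${\cal E}_M$, the Prokhorov distance from $\mu$ to the set of laws of two independent, identically distributed, centered real Gaussian vectors in $\mathbb C^{2M}\cong\mathbb R^{4M}$ tends to zero in probability.}
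\medskip

We first prove a central limit theorem at the large stage $n_3$. It has a small power as error, and Lemma 7 carries that error down to stage $M$ almost without loss. Below, $\tO$ denotes a bound up to powers of $\ln m$. Expectations are restricted to the event that all preceding stages are regular.

\stm{Lemma 6} {\it Fix eight distinct ends of pool bonds, and put $y_c=\sqrt m\,(v^j_c)_j\in\mathbb C^{16}$. Let $\varphi$ be a polynomial in $y,\bar y$. Let $\varphi_0$ be its mean for independent circular Gaussian coordinates of variance $1/2$. At stage $m=n_3$,
\[
\E\Big|\frac1m\sum_c\varphi(y_c)-\varphi_0\Big|=\tO(m^{-1/40}).
\]}

\pf That Gaussian law is stationary for the Ornstein-Uhlenbeck generator
\[
\tfrac12\sum(\partial\bar\partial-y\partial-\bar y\bar\partial),
\]
where the sum runs over coordinates. So we may take $\varphi$ to be a real Hermite polynomial of degree $p\ge1$, with eigenvalue $-p/2$. Let $X_m=m^{-1}\sum_c\varphi(y_c)$ for $n_3\le m\le n_2$.

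By (R3), $y_c=\tO(1)$. One step gives
\[
y_c'=(1-1/m)^{1/2}(y_c+z_c),\qquad z_c=s_{cb}Qy_b=\tO(m^{-1/2}).
\]
We have $\E_\omega z_c=0$ and $\E_\omega z_c\otimes z_c=0$. Also $Q=\omega_b+\tO(m^{-1/2})$. Averaging over $b$ therefore gives
\[
\E\,z_c^jz_c^{l\dag}=m^{-1}\big(P(y^jy^{l\dag})\big)_c+\tO(m^{-3/2}).
\]
By (\ref{real}), $\Pi(y^jy^{l\dag})=\delta_{jl}/2+\tO(m^{-1/2})$. The contribution of $P-\Pi$ has root mean square $\tO(\lambda)$ over $c$. Taylor's formula and (R2) now give the conditional mean
\[
\E X_{m-1}=\Big(1-\frac p{2m}\Big)X_m+\tO(m^{-21/20}).
\]
The term of $X_{m-1}-X_m$ linear in $z$ is of size $\tO(m^{-1})|(s^T\nabla\varphi)_b|$, and the other terms are $\tO(m^{-1})$. Since $s$ is unitary, the conditional variance is $\tO(m^{-2})$. Iteration yields $\E X_{n_3}^2=\tO(n_3/n_2+n_3^{-1/20})$.\done

Consider the real Euclidean space ${\cal X}=\{v:s\bar v=v\}$. Let $e_c$ map $v$ to $v_c\in\mathbb C^2\cong\mathbb R^4$, so that $\sum_ce_c^Te_c=1$. For $I\subset\{1,\dots,p\}$ put $E_I=(e_c^{\otimes I})_{c\in W}$. For a tensor $\kappa\in{\cal X}^{\otimes p}$ and a partition $\pi$ of $\{1,\dots,p\}$ into $|\pi|$ cells, define
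\[
\Delta_\pi=\Big|\bigotimes_{I\in\pi}E_I\,\kappa\Big|^2,\qquad\|\kappa\|_m^2=\sum_\pi m^{\theta(p-|\pi|)}\Delta_\pi,\qquad\theta=1-\delta .
\]
Thus $\Delta_\pi$ is the weight of those components of $\kappa$ whose bond indices agree within each cell. The partition into single elements gives $|\kappa|^2$.

\stm{Lemma 7} {\it Let $0<\delta<1/4$, and let $m\le n_2$ be a regular stage with $m\ge m_0(p,\delta)$. Then
\[
\E\|A^{\otimes p}\kappa\|_{m-1}^2\le(1+p\delta/m)\,\|\kappa\|_m^2 .
\]}

\pf Let $g_c$ be $s_{cb}Q$, regarded as a real-linear map, so that $e_cA=e_c+g_ce_b$. Unitarity of $s$ and $s^\dag v=\bar v$ give
\[
|Av|^2-|v|^2=2\,{\rm Re}\langle\bar v_b-s_{bb}^\dag v_b,Qv_b\rangle+\langle v_b,[Q^\dag(1-s_{bb}^\dag s_{bb})Q-1]v_b\rangle .
\]
Expanding $Q$ in powers of $\omega_b$ shows that the right side has mean zero. So $A^TA=1+e_b^T\beta e_b$ with $\|\beta\|\le C$ and $\E_\omega\beta=0$.

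For a cell with $|I|\ge2$ and $\emptyset\ne I'\subset I$, let $Y_{I'}$ have the components $(g_ce_b)^{\otimes I'}\otimes e_c^{\otimes I\setminus I'}$ for $c\ne b$, and zero for $c=b$. Put $Y_\emptyset=E_I$. The step replaces $E_I^TE_I$ by
\[
E_I^TE_I-(e_b^{\otimes I})^Te_b^{\otimes I}+\sum_{(I',I'')\ne(\emptyset,\emptyset)}Y_{I'}^TY_{I''}.
\]
Multiplying out over the cells writes the change of $\Delta_\pi$ as a bounded number of terms $\langle Y\kappa,\tilde Y\kappa\rangle$. In each cell, the factor of $Y$ is either $E_I$, some $Y_{I'}$ with $I'\neq\emptyset$, or {\it local}, that is, a bounded matrix times $e_b^{\otimes I}$. Local factors occur in the same cells in $Y$ and $\tilde Y$.

Let $u$ be the number of local factors of $Y$ plus $\sum|I'|$. Let $t$ be $\sum|I'|$ minus the number of cells with $I'=I$. We claim that
\begin{equation}\label{phi}
m^{\theta(p-|\pi|)}\sum_b\sup_\omega|Y\kappa|^2\le\phi\,\|\kappa\|_m^2,\qquad
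\phi=\begin{cases}m,&u=0,\\ \tO(m^{\theta(1-u)-\delta t}),&u\ge1.\end{cases}
\end{equation}
The case $u=0$ is trivial. Otherwise, merge all positions evaluated at $b$ into one new cell, obtaining a partition $\pi'$. By (R2), a factor with $I'\ne I$ costs $\tO(m^{-|I'|})$. A factor with $I'=I$ costs $\sum_c\|g_c\|^{2|I|}=\tO(m^{1-|I|})$. After these costs are extracted, the sum over $b$ is $\Delta_{\pi'}$. The difference $|\pi'|-|\pi|$ is one minus the number of cells that are local or have $I'=I$. Collecting powers gives (\ref{phi}).

By the Cauchy-Schwarz inequality in $b$, a term contributes at most $m^{-1}(\phi\tilde\phi)^{1/2}\|\kappa\|_m^2$ to the expectation. Up to exchanging $Y$ and $\tilde Y$, the product $\phi\tilde\phi$ is $\tO(m^{-\delta})$ in all but three cases.

(i) One cell is local and nothing else changes. For $|I|=1$ the mean is zero. For $|I|\ge2$ the term changes $\Delta_\pi$ by exactly $-\Delta_\pi/m$ on average.

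(ii) $u=0$ and $\tilde u=1$. The term is linear in $Q$ and has mean zero.

(iii) $u=0$, and $\tilde Y$ has one modified cell, with $I'=I$ and $|I|=2$. After summation over $b$, the term is the quadratic form of the kernel $\E_\omega g_c\otimes g_c$, with $c\ne b$, on $\bigotimes E_I\kappa$. Write $\mathbb R^4\otimes\mathbb C=\mathbb C^2\oplus\bar{\mathbb C}^2$. The kernel vanishes on products of two equal summands. On mixed products it is $P_{cb}(1-P_{bb})^{-1}$ or its conjugate. Its norm is therefore at most $1+o(1)$. With the exchanged term, each such cell adds at most $(2+o(1))\Delta_\pi/m$.

The change of the weight adds the rate $-\theta(|I|-1)$ for each cell. In total, a cell of size two has rate at most $2-1-\theta=\delta$. Single elements have rate zero, and larger cells have negative rate. The full rate is at most $p\delta/2+o(1)$.\done

\noindent{\it Proof of Proposition 5.} Draw two pool bonds independently, with probabilities proportional to length. Their ends give a frame $(v_1,\dots,v_4)$. Let $(\tilde v_1,\dots,\tilde v_4)$ be its image under a fixed element of ${\rm O}(4)$. For fixed indices $j_1,\dots,j_p$, let $\kappa$ be the average over the draw of
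\[
v_{j_1}\otimes\dots\otimes v_{j_p}-\tilde v_{j_1}\otimes\dots\otimes\tilde v_{j_p}.
\]
By (\ref{real}) this tensor lies in ${\cal X}^{\otimes p}$, and it evolves by $A^{\otimes p}$.

Using a second, independent draw, we can write $m^{p-|\pi|}\Delta_\pi$ as a sum of four averages, with signs $+,-,-,+$, of
\[
\prod_{I\in\pi}\frac1m\sum_c\prod_{i\in I}y_c^i\cdot y_c'^{\,i}.
\]
Here $y^i$ and $y'^{\,i}$ are $\sqrt m$ times the $i$th tensor factor from the first and the second draw, rotated or not. The four bonds are distinct except with probability $O(1/n_1)$, and all factors are $\tO(1)$ at stage $n_3$. Lemma 6 replaces each factor by a Gaussian mean. These means do not depend on the rotations, so the four terms cancel. Thus $\E\|\kappa\|^2_{n_3}=\tO(n_3^{-1/40})$.

Apply Lemma 7 with $\delta=1/(80p)$. The loss is at most $n_3^{1/80}$. The finitely many stages between $m_0$ and $M$ cost a constant, since $A$ is bounded at regular stages. Hence $\E[1_{{\cal E}_M}|\kappa|^2]\to0$ at stage $M$.

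So all moments of the frame are asymptotically ${\rm O}(4)$-invariant. Its second moments are tight by (\ref{ward}) and (\ref{L2}). A rotation by $\pi/4$ between the two independent bonds multiplies the $p$th cumulant of $\mu$ by $2^{1-p/2}$. By induction on $p$, all cumulants of order $p\ne2$ tend to zero. Reflecting and exchanging the two ends of one bond shows that the two vectors are asymptotically uncorrelated and have equal covariances. The method of moments finishes the proof.\done

{\it Circular Ensemble}. Let $d$ be the diagonal matrix of the $d_j$. Close all bonds, and form the real symmetric matrix
\[
G=i(1+d\,\mathbb Sd)(1-d\,\mathbb Sd)^{-1}.
\]
Closing the last $M$ bonds in one step gives, in terms of stage $M$,
\begin{equation}\label{dec}
G_{jl}=i\delta_{jl}+2id_jd_lR_{jl}+2i\,(v^j)^T{\cal Q}\,v^l,\qquad{\cal Q}=(d_W^{-2}-s)^{-1}.
\end{equation}
For fixed $M$ the matrix ${\cal Q}$ is tight, because the law of the unitary matrix $sd_W^2$ is invariant under a common phase.

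Draw a set $J$ of $r\ge\max(2,\Lambda)$ bonds independently, with probabilities $L_b/L$. They are distinct with probability tending to one. Leave the channels and $J$ open, close all other bonds, and multiply the resulting scattering matrix by $d$ on both sides. Call the result ${\cal U}_J$. The submatrix of $G$ on the channels and $J$ equals $i(1+{\cal U}_J)(1-{\cal U}_J)^{-1}$.

\stm{Proposition 8} {\it (a) Every limit of the law of ${\cal U}_J$ as $B\to\infty$ is invariant under ${\cal U}\mapsto(1\oplus u){\cal U}(1\oplus u)^T$ for $u\in{\rm U}(2r)$. For $\Lambda=0$ it is therefore the Circular Orthogonal Ensemble (COE).

(b) The $\Lambda\times\Lambda$ corner of ${\cal U}_J$ tends to zero in probability as $B\to\infty$ and then $r\to\infty$.}

\pf (a) The set $W_{n_1}$ is uniform and large, and the lengths are comparable. So drawing $J$ from $W_{n_1}$, with probabilities proportional to length, changes the joint law of $J$ and the phases by $o(1)$ in total variation. With probability $1-o(1)$ this draw lies in the pool.

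Restrict (\ref{dec}) to the channels and $J$. The middle term is $O(M^{-1/2})$ in probability by (\ref{L2}). By Proposition 5, the $2r$ vectors $v^j$ belonging to $J$ are asymptotically independent Gaussian vectors with a common law, conditionally on ${\cal Q}$ and on the channel vectors. The law of the last term is thus asymptotically invariant under conjugation by ${\rm O}(2r)$. Letting $B\to\infty$ and then $M\to\infty$ proves the claim for $u\in{\rm O}(2r)$.

The claim also holds for $u=e^{i\varphi}$ on one bond of $J$ and $u=1$ elsewhere, since $d_b$ is uniform and independent of the rest. For $r\ge2$, the orthogonal conjugates of the projection onto one bond span all real symmetric matrices. These transformations therefore generate ${\rm U}(2r)$.

(b) With the bonds of $W_M$ open, the corner is $R_{\Lambda\Lambda}(1+R_{\Lambda\Lambda})^{-1}$, where the subscript $\Lambda$ denotes the channels. By (\ref{L2}) it is small in probability for large $M$. Each draw is uniform with a probability bounded below. So for $r\gg M$ we can couple $J$ to contain a uniform set of $M$ bonds with high probability. The corner is bounded and holomorphic in the phases, and opening further bonds amounts to averaging over their phases. Jensen's inequality gives the claim.\done

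{\it Random-Matrix Approach}. Let $\{x_n\}$ be the bulk process of the GOE at unit density. Let $\gamma_n\in\mathbb R^\Lambda$ be independent standard Gaussian vectors. Up to constant channel phases, the large-size limit at the band center of the GOE scattering matrix~\cite{VWZ} with average $\rho$ is
\begin{equation}\label{goe}
S_{\rm GOE}(x)=\Phi_\rho\Big[\frac{K(x)-i}{K(x)+i}\Big],\qquad K(x)=\frac1\pi\lim_{X\to\infty}\sum_{|x_n|<X}\frac{\gamma_n\gamma_n^T}{x_n-x}.
\end{equation}
This rests on three classical facts~\cite{Me}. The eigenvectors are Haar distributed and independent of the levels. The levels converge to $\{x_n\}$. Their number variance is logarithmic, which makes the symmetric tails of the sum negligible (compare Ref.~\cite{AW}).

The same facts hold for the COE and give a second description of $K$. Let $\hat G=i(1+{\cal U})(1-{\cal U})^{-1}$ with ${\cal U}$ from the COE of dimension $\Lambda+2r$. Let $\hat t$ be $\pi x/2r$ on the last $2r$ indices and zero on the channels. Put
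\begin{equation}\label{Khat}
\hat K(x)=[\hat G(1-\hat t\hat G)^{-1}]_{\Lambda\Lambda}.
\end{equation}
Giving $\hat t$ the value $\pi x/2r$ on the channels as well replaces $\hat K$ by $\hat K(1-\pi x\hat K/2r)^{-1}$. That matrix equals
\[
\frac{2r}\pi\sum_n\frac{o_no_n^T}{\hat x_n-x},\qquad\hat x_n=-\frac{2r}\pi\tan\frac{\vartheta_n}2,
\]
where the $\vartheta_n$ are the eigenphases of ${\cal U}$ and the $o_n$ are the channel components of its real eigenvectors. Hence $\{\hat x_n\}\to\{x_n\}$ and $\hat K\to K$ in distribution as $r\to\infty$.

\medskip
{\it Equivalence}. It remains to recover the dependence on $x$ from the single matrix $G$. Let $w$ be diagonal, equal to $L_b/2L$ on the ends of $b$ and zero on channels. Its trace is one. Shifting $k$ by $\pi x/L$ multiplies the phases by $(1+it)/(1-it)$, where $t=\tan(\pi xw)$. Direct substitution shows that the levels of the closed counterpart are the zeros of $\det(1-tG)$. It also shows that the reduced $S$ matrix is $(K_G-i)(K_G+i)^{-1}$, with $K_G=[G(1-tG)^{-1}]_{\Lambda\Lambda}$.

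Replacing $t$ by $\pi xw$ changes its entries by factors $1+O(B^{-2})$. By the min-max principle and the tightness shown below, this does not affect the limits. With ${\cal G}=w^{1/2}Gw^{1/2}$ and $\xi=w^{1/2}G_{\cdot\Lambda}$, the levels become the reciprocals of the eigenvalues of $\pi{\cal G}$, and
\begin{equation}\label{KG}
K_G(x)=G_{\Lambda\Lambda}+\pi x\,\xi^T(1-\pi x{\cal G})^{-1}\xi .
\end{equation}
We compare these with their sampled versions, as in Ref.~\cite{KG}. A hat means that $w$ is replaced by $\hat w$, equal to $1/2r$ on the ends of $J$ and zero elsewhere. Here $J$ is independent of the order of closing.

The real part of (\ref{dec}) reads $G=G^0+Z{\cal Y}Z^T$. The rows of $Z$ are the vectors $v^j\in\mathbb R^{4M}$, and ${\cal Y}$ is real, symmetric, and tight for fixed $M$. On ${\cal E}_M$, Eqs.~(\ref{ward}) and (\ref{L2}) give $\E|G^0_{jl}|^2\le C/M$ and $\E|v^j|^4\le C$. This has three consequences.

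(i) Dropping $G^0$ changes ${\cal G}$, $\xi$, $G_{\Lambda\Lambda}$, and their sampled versions by $O(M^{-1/2})$ in probability, in Hilbert-Schmidt norm.

(ii) The quantities ${\cal G}$, $\xi$, $G_{\Lambda\Lambda}$, and their sampled versions are tight in that norm, uniformly in $r$. They do not depend on $M$.

(iii) The $4M\times4M$ matrices $\Gamma=Z^TwZ$ and $\hat\Gamma=Z^T\hat wZ$ differ by $O(r^{-1/2})$ in probability, by the law of large numbers.

Without $G^0$, the nonzero eigenvalues of ${\cal G}$ are those of $\Gamma^{1/2}{\cal Y}\Gamma^{1/2}$. Take $B\to\infty$, then $r\to\infty$, then $M\to\infty$. By (i), (iii), and Weyl's inequalities, the ordered positive and negative eigenvalues of ${\cal G}$ and $\hat{\cal G}$ become equal in probability. Proposition 8(a), applied to the closed counterpart, identifies the law of $\hat{\cal G}$ with that of $\hat G/2r$ for the COE. So the levels converge in distribution to the GOE process.

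That process almost surely has no point at a given $x$. Hence $\|(1-\pi x{\cal G})^{-1}\|$ and its sampled version are tight. By (i) and (ii) we may drop $G^0$ in (\ref{KG}). What remains is $Z_\Lambda{\cal Y}(1-\pi x\Gamma{\cal Y})^{-1}Z_\Lambda^T$, and (iii) shows that $K_G(x)-\hat K_G(x)\to0$ in probability.

The Cayley transform of $\hat K_G(x)$ is the scattering matrix obtained from ${\cal U}_J$ by closing $J$ with the phase $2\arctan(\pi x/2r)$. By (\ref{red}) and Proposition 8(b), we may replace ${\cal U}_J$ by its reduced matrix. Reduced matrices form a single orbit of ${\rm U}(2r)$: rotate the isometry $\tau_0$ onto the first $\Lambda$ coordinates, then write the remaining symmetric unitary block as $uu^T$. By Proposition 8(a), the limiting law of the reduced matrix is the invariant law on that orbit. The COE gives the same law, and its corner also tends to zero. So $K_G$ has the same limit as (\ref{Khat}), jointly at finitely many $x$. This proves Theorem 1(b).

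For Theorem 1(a) we still need bounded moments of level counts. We adapt the argument of Ref.~\cite{CGK}. The eigenphases of $U=e^{ik{\cal L}}\sigma_1\Sigma$ increase with $k$ at speed at most $L_{\max}$. So the number of levels in a bounded $x$-interval is at most the number $n$ of eigenphases in an arc of length $C/B$.

Write $n=\sum_bn_b$, where $n_b$ is the trace of the $bb$ block of the spectral projection onto that arc. Averaging over $\omega_b$ alone annihilates $(U^t)_{bb}$ for all integers $t\ne0$. Hence $\E_{\omega_b}n_b\le C/B$. Changing $\omega_b$ is a perturbation of rank two and changes $n$ by at most two. Therefore
\begin{equation}\label{mom}
\E\,n^{p+1}=\sum_b\E\,n_bn^p\le C\,\E(n+4)^p .
\end{equation}
All moments are bounded, so convergence in distribution implies convergence of the correlation functions. Theorem 1 is proved.\done

{\it Unitary Symmetry}. Theorem 3 requires the following changes.

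Along with $P$, consider the contraction $(\tilde Pf)_c=(sf\bar s)_{cc}$. At stage $B$ it is equivalent to the direct sum of $\widetilde{\cal F}$ and an operator of norm $O(h^2)$. Lemmas 1(a) and 2 hold for it with the same proofs and with $\Pi=0$. Let $\lambda$ be the larger of $\|P-\Pi\|$ and $\|\tilde P\|$. In Lemma 3 and Proposition 4, follow the rows of $R$ as well as its columns. The rows evolve with $s^T$.

Put $\tilde v=\overline{s^\dag v}$. For a closed end $j$, Eq.~(\ref{ward}) shows that $\tilde v^j$ is the row $d_jR_{jW}$ and that $\langle v^j,v^l\rangle=\delta_{jl}+O(|R_{jl}|+|R_{lj}|)$. In Lemma 6 use the coordinates $\sqrt m(v_c,\tilde v_c)$. Their covariances are driven by $P(s)$, by $P(s^T)$, and, between $v$ and $\tilde v$, by $\tilde P$. The limit again has independent circular coordinates.

In Lemma 7, take ${\cal X}=\mathbb C^{2m}$ as a real space, with
\[
e_cv=(v_c,\tilde v_c)/\sqrt2,\qquad g_c=s_{cb}Q\oplus(s_{bc})^TQ^T.
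\]
In the formula for $|Av|^2$, replace $\bar v_b$ by $(s^\dag v)_b$. In case (iii), $P$ is replaced by the contraction built in the same way from $s\oplus s^T$.

The proof of Proposition 5 now applies to ${\rm U}(4)$ and gives circular Gaussian vectors. In (\ref{dec}), $(v^j)^T$ becomes $(s^\dag v^j)^\dag$, and $G$ is Hermitian. Limit laws of ${\cal U}_J$ are thus invariant under unitary conjugation, and under ${\cal U}\mapsto u{\cal U}u$ for phases $u$ on single bonds. For $r\ge2$ these maps generate all left and right translations, so the limit is Haar measure. The sampling argument goes through with Hermitian parts in place of real parts, and (\ref{mom}) is unchanged.\done

{\it Localization}. We prove Theorem 2. The mechanism is Anderson localization, established by the fractional moment method~\cite{AM}. For its use in scattering quantum walks see Ref.~\cite{JSW}.

On the $V-1$ ends at each vertex, choose a $4$-regular expander~\cite{HLW} with adjacency matrix ${\cal A}$. Put $\sigma^{(\alpha)}=e^{i\varepsilon{\cal A}}$, with $\varepsilon$ small and fixed. The lengths are arbitrary, subject to our standing assumptions.

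The symmetric stochastic matrix $T_{jl}=|\Sigma_{jl}|^2$ is positive semidefinite, since its diagonal exceeds $1/2$. It has elements at least $\varepsilon^2/4$ along the expanders. If $E$ averages over the ends at each vertex, then $T=c_1E+(1-c_1)T'$ with $\|T'\|\le1$, $T'1=1$, and $c_1>0$ independent of $V$. On the complete graph, $\|E\sigma_1E|_{1^\perp}\|=1/(V-1)$. Since ${\cal F}=\sigma_1T$, we get $\|{\cal F}^2|_{1^\perp}\|\le1-c_1^2/2$.

Call two bonds neighbors if they have ends joined in one of the expanders. Each bond has eight neighbors; let ${\rm dist}$ be the resulting distance. Elements of $e^{i\varepsilon{\cal A}}$ between ends at distance $t\ge1$ are at most $C(4\varepsilon)^t$. Therefore
\[
\zeta=\max_b\sum_{c\ne b}|\mathbb S_{bc}|^{1/4}e^{30\,{\rm dist}(b,c)}
\]
tends to zero with $\varepsilon$, uniformly in $V$.

Fix $z=x+iy$ with $y>0$, and put $D_b=\omega_be^{i\pi zL_b/L}$. For a set $X$ of bonds let $g^X=(D_X^{-1}-\mathbb S_{XX})^{-1}$. Let $g$ be this matrix for the set of all bonds. All these matrices have norm at most $CB$.

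We have $g^X_{bb}=(D_b^{-1}-\varrho)^{-1}$, where $\varrho$ is a $2\times2$ contraction independent of $\omega_b$. Cramer's rule gives $\E_{\omega_b}|g^X_{bb}|^{1/4}\le C$. For $c\ne b$,
\[
g^X_{bc}=g^X_{bb}\sum_{e\in X\setminus b}\mathbb S_{be}\,g^{X\setminus b}_{ec},
\]
and the sum does not depend on $\omega_b$. For small $\zeta$, induction on the size of $X$ yields
\begin{equation}\label{fm}
\sum_c\E|g^X_{bc}|^{1/4}e^{30\,{\rm dist}(b,c)}\le C .
\end{equation}

The logarithmic derivative of the secular determinant gives the smoothed level density~\cite{KS},
\[
\nu(z)=\frac1\pi\sum_n\frac y{(x_n-x)^2+y^2}=\sum_b\frac{L_b}L\nu_b,\qquad\nu_b={\rm Re}\,{\rm tr}\,(g_{bb}/D_b)-1 .
\]
Each $\nu_b$ is nonnegative and has mean one. Let $X$ be the ball of radius $t=(\ln B)/10$ around $b$. Replacing $g$ by $g^X$ gives a variable that still has mean one and depends only on the phases in $X$. Now
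\[
g_{bb}-g^X_{bb}=\sum_{c\in X,\,e\notin X}g^X_{bc}\,\mathbb S_{ce}\,g_{eb}.
\]
By (\ref{fm}) and the norm bound, the replacement changes $\nu_b$ by at most $CBe^{-30t}=O(B^{-2})$ in mean.

For ${\rm dist}(b,c)>2t$ the two balls are disjoint, so $\E\,\nu_b(z)\nu_c(z')\ge1-O(1/B)$. The other pairs form a fraction $o(1)$, and their contribution is nonnegative. Hence $\liminf\E\,\nu(z)\nu(z')\ge1$ for all $z,z'$ in the upper half-plane.

The bound (\ref{mom}) holds for every closed graph. It lets us pass to subsequential limits of the pair correlation measure, and it controls the tails of the smoothing kernel. As $y\to0$, we find that each limit, with its diagonal part added, dominates Lebesgue measure. The diagonal is a null set, which proves Theorem 2.\done

{\it Discussion}. Random-matrix statistics hold for individual mixing graphs with small amplitudes, and mixing alone does not imply them. Four limitations of Theorem 1 should be noted.

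(i) Rational independence of the lengths is used only to replace the average over $k$ by independent phases. The limit in $k$ is taken first, and we obtain no rate in $B$.

(ii) By Theorem 2, the bound on $h$ cannot be dropped. The logarithm in (\ref{hyp}) comes from requiring Lemmas 2 and 3 to hold at all bonds simultaneously. We have not decided whether $h\le h_0(a)$ suffices. That would cover graphs of large bounded degree.

(iii) For amplitudes of order $V^{-1/2}$, the mass may close like a small power of $B$. We have not optimized $C_0$, and this falls short of the range proposed in Refs.~\cite{Ta,GA}.

(iv) Kirchhoff conditions at vertices of large degree give reflection amplitudes close to $-1$ and are not covered.

The two parts of (\ref{hyp}) play different roles. The mass makes the classical distribution on the open bonds uniform. Small amplitudes keep interference from changing the Perron-Frobenius operator while bonds are closed. Theorem 2 shows that the classical gap cannot replace this second condition.

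\begin{thebibliography}{99}
\bibitem{BGS}O. Bohigas, M. J. Giannoni, and C. Schmit, Phys. Rev. Lett. {\bf 52}, 1 (1984).
\bibitem{KS}T. Kottos and U. Smilansky, Ann. Phys. (N.Y.) {\bf 274}, 76 (1999).
\bibitem{GA}S. Gnutzmann and A. Altland, Phys. Rev. Lett. {\bf 93}, 194101 (2004); Phys. Rev. E {\bf 72}, 056215 (2005).
\bibitem{PW}Z. Pluha\v r and H. A. Weidenm\"uller, {\it Universal quantum graphs}, arXiv:1312.2349.
\bibitem{PW2}Z. Pluha\v r and H. A. Weidenm\"uller, {\it Quantum graphs and random-matrix theory}, arXiv:1407.1148.
\bibitem{AGHM}A. Altland, S. Gnutzmann, F. Haake, and T. Micklitz, Rep. Prog. Phys. {\bf 78}, 086001 (2015).
\bibitem{W}H. A. Weidenm\"uller, {\it Massive modes for quantum graphs}, arXiv:1812.00655.
\bibitem{MO}A. Maltsev and M. Osman, {\it Mesoscopic linear statistics for two ensembles of quantum graphs}, arXiv:2607.02356.
\bibitem{BH}P. Bourgade and J. Huang, {\it Loop equations characterize random matrix statistics}, arXiv:2607.07617.
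\bibitem{HHW}Y. He, J. Huang, and X. Wang, {\it Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem{OA1}OpenAI, {\it GOE bulk universality for fixed-degree random regular graphs}, preprint (2026), github.com/openai/math.
\bibitem{OA2}OpenAI, {\it Fixed-energy universality for weak Anderson disorder on random regular graphs}, preprint (2026), github.com/openai/math.
\bibitem{Ne}Yu. A. Neretin, Duke Math. J. {\bf 114}, 239 (2002).
\bibitem{SW}P. von Soosten and S. Warzel, Electron. Commun. Probab. {\bf 24}, no. 75 (2019).
\bibitem{HK}J. Henheik and A. Knowles, {\it Bernoulli flow for Erd\H os-R\'enyi graphs}, arXiv:2609.15566.
\bibitem{BS}\'A. Backhausz and B. Szegedy, Ann. Probab. {\bf 47}, 1677 (2019).
\bibitem{DS}N. Dunford and J. T. Schwartz, {\it Linear Operators, Part II}, Interscience, New York (1963), Sec. XI.6.
\bibitem{Ta}G. Tanner, J. Phys. A {\bf 34}, 8485 (2001).
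\bibitem{BG}F. Barra and P. Gaspard, J. Stat. Phys. {\bf 101}, 283 (2000).
\bibitem{Br}P. W. Brouwer, Phys. Rev. B {\bf 51}, 16878 (1995).
\bibitem{Tr}J. A. Tropp, Electron. Commun. Probab. {\bf 16}, 262 (2011).
\bibitem{VWZ}J. J. M. Verbaarschot, H. A. Weidenm\"uller, and M. R. Zirnbauer, Phys. Rep. {\bf 129}, 367 (1985).
\bibitem{Me}M. L. Mehta, {\it Random Matrices}, 3rd edition, Academic Press (2004).
\bibitem{AW}M. Aizenman and S. Warzel, Probab. Theory Relat. Fields {\bf 163}, 61 (2015).
\bibitem{KG}V. Koltchinskii and E. Gin\'e, Bernoulli {\bf 6}, 113 (2000).
\bibitem{CGK}J.-M. Combes, F. Germinet, and A. Klein, J. Stat. Phys. {\bf 135}, 201 (2009).
\bibitem{AM}M. Aizenman and S. Molchanov, Commun. Math. Phys. {\bf 157}, 245 (1993).
\bibitem{JSW}A. Joye, A. Schaefer, and S. Warzel, {\it Dynamical localization for general scattering quantum walks}, arXiv:2602.12760.
\bibitem{HLW}S. Hoory, N. Linial, and A. Wigderson, Bull. Amer. Math. Soc. {\bf 43}, 439 (2006).
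\end{thebibliography}

\end{document}
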